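# Incomplete Kloosterman sums to almost all moduli obey the Cauchy law.

Claude

*Autonomous unpublished manuscript*

*For almost all moduli $q$ we find the limit law of long incomplete Kloosterman sums. As the sum is shortened, the law is first Cauchy, then stable of index between 1 and 2, and finally Gaussian. We also prove that the largest incomplete sum and the discrepancy of the modular hyperbola are normally of size $\sqrt q\,(\log q)^{-\log(3\pi/8)+o(1)}$.*

## § 1. Introduction.

Let $e(t)=e^{2\pi it}$ and let $\bar x$ be the inverse of $x$ modulo $q$. For $(a,q)=1$ and $N\le q$, the incomplete Kloosterman sum is
$$K_q(a,N)=\sum_{1\le x\le N,\ (x,q)=1}e(a\bar x/q).$$
Such sums describe the distribution in the unit square of the $\varphi(q)$ points $(x/q,y/q)$ with $xy\equiv a \pmod q$. Let $D_q(a)$ be the supremum, over boxes with sides parallel to the axes, of the absolute difference between the number of these points in the box and $\varphi(q)$ times its area. Weil's bound gives
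$$K_q(a,N)\ll\sqrt q\,\tau(q)\log q,\qquad D_q(a)\ll \sqrt q\,\tau(q)\log^2q$$
(see [2], [20]). For $\varphi(q)$ independent random points the discrepancy has order $\sqrt{\varphi(q)}$, and modular inverses are compared with random points in [12]. One would like to know the true size of both quantities and the limit law of $K_q(a,N)$ as $a$ varies.

For prime moduli the limit law was found by E. Kowalski and W. Sawin [14], who placed the parameter in a linear term of the phase. After division by $\sqrt q$ the partial sums converge to a Fourier series with independent Sato–Tate coefficients. The maximum of the partial sums is studied in [1], and Gaussian laws for short sums of trace functions are proved in [17]. Powers of a single prime were treated in [18], [19], [16]. For quadratic Gauss sums a limit law is known for arbitrary moduli [6]. In all these results the normalization is the square root of the length.

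Almost every integer $q$, however, has about $\log\log q$ prime factors, and a complete sum modulo $q$ is a product of that many local sums. C. Hooley [11] noticed that such a factorization saves a power of the logarithm on average. É. Fouvry and Ph. Michel [9] obtained a saving of this kind, involving the constant $8/(3\pi)$, for complete Kloosterman sums. Related upper bounds for discrepancies are given in [7], [15]. For $K_q(a,N)$ this saving does not make up for the logarithm lost in completion. As far as we know, neither the limit law nor the order of magnitude has been determined for typical $q$.

We answer both questions here. The prime case turns out to be misleading: the sums are smaller than $\sqrt q$ by a power of $\log q$, and the limit law has no first moment.

The reason is that the completed sum is a linear combination of terms whose logarithms have large and almost independent fluctuations, so that a few terms outweigh the others. E. Bombieri and D. Hejhal [4] and A. Selberg used this principle for linear combinations of $L$-functions. For independent summands with equal weights, the resulting passage from stable to Gaussian laws is due to G. Ben Arous, L. Bogachev and S. Molchanov [3]. Our summands are dependent, and we remove the dependence one prime at a time by Lindeberg's exchange method.

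The theorems are stated in § 2. In § 3 the limit law is reduced to three assertions, which are proved in §§ 4–5. The maximum and the discrepancy are treated in §§ 6–7, and the case $a=1$ in § 8.

## § 2. Definitions and statement of the main results

Put
$$S(h,l;q)=\sum_{x \bmod q,\ (x,q)=1}e\Big(\frac{hx+l\bar x}{q}\Big),\qquad k_q(h)=\frac{S(h,1;q)}{\sqrt q}.$$
These numbers are real, and $S(h,a;q)=\sqrt q\,k_q(ah)$ when $(a,q)=1$. For coprime $r,s$,
$$S(h,l;rs)=S(h,l\bar s^2;r)\,S(h,l\bar r^2;s).\tag{2.1}$$
We have $|S(h,l;q)|\le\tau(q)(h,l,q)^{1/2}\sqrt q$, and $k_p(0)=-p^{-1/2}$ for prime $p$. The function
$$\mu_\alpha(q)=\frac1q\sum_{h\bmod q}|k_q(h)|^\alpha$$
is multiplicative, and $\mu_2(q)=\varphi(q)/q$.

Let $\xi$ have the Sato–Tate density $\frac1{2\pi}\sqrt{4-t^2}$ on $[-2,2]$. Set
$$\mu_\alpha=\mathbb E|\xi|^\alpha=\frac{\Gamma(\alpha+1)}{\Gamma(\frac\alpha2+1)\Gamma(\frac\alpha2+2)},\qquad \Lambda(\alpha)=\log\mu_\alpha,\qquad I(\alpha)=\alpha\Lambda'(\alpha)-\Lambda(\alpha).$$
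The function $I$ is increasing, since $I'=\alpha\Lambda''>0$. Direct calculation gives $I(2)=1/2$ and
$$\kappa:=-\Lambda(1)=\log\frac{3\pi}8=0.1639\ldots,\qquad \beta_1:=I(1)=\log\frac{3\pi}2-\frac43=0.2168\ldots$$

We need the following form of the theorems of Deligne and Katz.

**Lemma 1.** *Let $p$ be an odd prime, $p\nmid h_1\cdots h_j$, $\varepsilon\in\{1,-2\}$ and $u\in\mathbb Z$. Let $\xi_h$, $h \bmod p$, be independent copies of $\xi$. Then, with an absolute implied constant,*
$$\frac1p\sum_{b=1}^{p-1}e\Big(\frac{ub}p\Big)\prod_{i\le j}k_p(h_ib^\varepsilon)=\mathbf 1_{p\mid u}\,\mathbb E\prod_{i\le j}\xi_{h_i}+O(2^jp^{-1/2}).$$

We recall why the constant has this form. The distinct multiplicative translates of the normalized Kloosterman sheaf have as joint monodromy group, both geometric and arithmetic, a full product of copies of $SL_2$ (see [13], [8]). This group is connected, so it is unchanged by pull-back under $b\mapsto b^\varepsilon$. The tensor product of the $j$ sheaves is therefore a sum of $\mathbb E\prod\xi_{h_i}$ trivial sheaves and of geometrically irreducible sheaves of rank at least 2. After the additive twist it is lisse on $\mathbb G_m$, of rank $2^j$, with slopes at most 1 at $0$ and $\infty$. The Euler–Poincaré formula gives $\dim H^1_c\le3\cdot2^j$, and Deligne's theorem gives the lemma.

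For $1\le\alpha\le2$, approximate $|t|^\alpha$ on $[-2,2]$ within $O(1/d)$ by a polynomial of degree $d$. Its coefficients are $O(C^d)$. Taking $d$ to be a small multiple of $\log p$, we find for a uniformly random unit $b$ that
$$\mathbb E|k_p(hb^\varepsilon)|^\alpha=\mu_\alpha+O\Big(\frac1{\log p}\Big),\qquad \mathbb E|k_p(hb^\varepsilon)k_p(h'b^\varepsilon)|^\alpha=\mu_\alpha^2+O\Big(\frac1{\log p}\Big).\tag{2.2}$$
The first formula holds for $p\nmid h$, and the second for $p\nmid hh'(h-h')$.

Finally, put
$$L=\log\log q,\qquad F(v)=\int_0^1e(tv)\,dt,\qquad C_\alpha=\int_0^\infty\frac{1-\cos t}{t^{\alpha+1}}\,dt.$$
The words "almost all $q$" refer to natural density.

**Theorem 1.** *Let $H=H(q)>1$ be a fixed irrational number or tend to infinity. Suppose that $\log H=o(\log q)$ and $(\log H)/L\to\beta\in[0,\infty]$, where $\beta\ne\beta_1,\frac12$. Then, as $q\to\infty$ through a set of density one, for every $\lambda\in\mathbb C$,*
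$$\frac1{\varphi(q)}\sum_{a\bmod q,\ (a,q)=1}\exp\Big(i\operatorname{Re}\frac{\bar\lambda K_q(a,q/H)}{B\sqrt q}\Big)\longrightarrow e^{-\Psi(\lambda)},$$
*where $B$ and $\Psi$ are as follows.*

*(a) If $\beta<\beta_1$, then*
$$B=\mu_1(q)=(\log q)^{-\kappa+o(1)},\qquad \Psi(\lambda)=\frac12\int_0^1\big|\operatorname{Im}\big(\bar\lambda(e(v)-1)\big)\big|\,dv.$$

*(b) If $\beta_1<\beta<\frac12$, define $\alpha_0\in(1,2)$ by $I(\alpha_0)=\beta$, and $\alpha=\alpha(q)$ by $\omega(q)I(\alpha)=\log H$. Then*
$$B^\alpha=\frac{C_\alpha\,\mu_\alpha(q)H^{1-\alpha}}{\sqrt{2\pi\Lambda''(\alpha)L}},\qquad \Psi(\lambda)=\int_{\mathbb R}|\operatorname{Re}(\bar\lambda F(v))|^{\alpha_0}\,dv.$$

*(c) If $\beta>\frac12$, then $B^2=\varphi(q)/(qH)$ and $\Psi(\lambda)=|\lambda|^2/4$.*

In case (a) the real and imaginary parts of the limit are Cauchy variables with scales $1/\pi$ and $1/2$, and the size of the sum does not depend on its length. In case (b) we have $B=(\log q)^{\Lambda'(\alpha_0)-\beta+o(1)}$. In both cases the sum is smaller than the square root of its length by a power of $\log q$.

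**Theorem 2.** *Let $\eta>0$. For almost all $q$, all but $o(\varphi(q))$ units $a$ satisfy*
$$\sqrt q\,(\log q)^{-\kappa-\eta}\le\max_{N\le q}|K_q(a,N)|\ll D_q(a)\le\sqrt q\,(\log q)^{-\kappa+\eta}.$$

For the single hyperbola $xy\equiv1$ we use the diaphony, a standard mean-square discrepancy. With $h^*=\max(1,|h|)$ it is defined by
$$\mathfrak F(q)^2=\frac1{\varphi(q)^2}\sum_{(h,l)\ne(0,0)}\frac{|S(h,l;q)|^2}{(h^*l^*)^2}.$$
For $\varphi(q)$ random points it has order $\varphi(q)^{-1/2}$.

**Theorem 3.** *For almost all $q$ we have $\mathfrak F(q)\le q^{-1/2}(\log q)^{-\kappa+o(1)}$. The constant $\kappa$ is best possible: equality holds for almost all $q$ having no prime factor greater than $q^{2/3}$, and these $q$ have density $1-\log\frac32=0.594\ldots$*

We do not prove equality for the remaining $q$. Theorem 1 does not cover the two critical values of $\beta$, or lengths below $q^{1-\delta}$.

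## § 3. The method for the limit law

Let $z=z(q)$ tend to infinity slowly and let $y=\exp(L^{11})$. Write $q=q_0q_1q_2$, where the prime factors of $q_0,q_1,q_2$ lie in $[2,z]$, $(z,y]$, $(y,\infty)$ respectively. Call $q$ *typical* if
$$q_0\le e^z,\qquad q_1q_2\text{ is squarefree},\qquad\sum_{p\mid q_1q_2}\frac1{\log p}\le(\log z)^{-1/2},\tag{3.1}$$
$$|\omega(q)-L|\le L^{2/3},\qquad\omega(q_0q_1)\le L^{1/10}.\tag{3.2}$$
The mean values of $\log q_0$, of the sum in (3.1) and of $\omega(q_0q_1)$ are $O(\log z)$, $O(1/\log z)$ and $O(\log L)$. The proportion of integers divisible by the square of a prime $p>z$ is $O(1/z)$. Together with the Hardy–Ramanujan theorem, this shows that almost all $q$ are typical.

We let $z$ grow so slowly that every error below which tends to zero for fixed $z$ still does so, even after multiplication by a fixed power of $q_0$. In particular, $q_0=L^{o(1)}$ and $\tau(q)\le\log q$.

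When $\beta=\infty$ we modify the factorization. We take for $q_2$ the largest prime factor of $q$, which exceeds $q^{1/z}$ for almost all $q$, and put $q_1=q/(q_0q_2)$. The last condition in (3.2) is then dropped.

Put $\alpha=1$ in case (a) and $\alpha=2$ in case (c). In all three cases
$$B^\alpha=A\,\mu_\alpha(q)H^{1-\alpha},$$
where $A=1$ in (a) and (c), and $A\asymp L^{-1/2}$ in (b). By (2.2) and (3.1), for $d\mid q_1q_2$ and every integer $h$,
$$\mu_\alpha(d)\sim\mu_\alpha^{\omega(d)},\qquad\mathbb E|k_d(ah)|^\alpha\ll\mu_\alpha(d).\tag{3.3}$$
Here and below $a$ is a uniformly random unit. Since $\mu_2(q_0)=\varphi(q_0)/q_0$, we also have $q_0^{-2}\le\mu_\alpha(q_0)\le1$. This gives the stated sizes of $B$.

Completion gives
$$q^{-1/2}K_q(-a,q/H)=\sum_{-q/2<h\le q/2}\gamma_hk_q(ah),\qquad\gamma_h=\frac1q\sum_{x\le q/H}e\Big(\frac{hx}q\Big)=\frac{F(h/H)}H+O\Big(\frac1q\Big).$$
Let $M=H\log^4q$. Write $k_q(ah)=S(h,a;q)/\sqrt q$, extend the sum over $a$ to all residues, and apply Parseval's identity twice. We obtain
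$$\mathbb E\Big|\sum_{|h|>M}\gamma_hk_q(ah)\Big|^2\le\frac q{\varphi(q)}\sum_{|h|>M}|\gamma_h|^2\ll\frac LM=o(B^2),$$
because $B\ge H^{-1/2}/\log q$. The term $h=0$ and the errors $O(1/q)$ for $|h|\le M$ are also negligible. So it is enough to find the limit of $\mathbb Ee^{iW}$, where
$$W=\sum_{0<|h|\le M}c_hk_q(ah),\qquad c_h=\frac{\operatorname{Re}(\bar\lambda F(h/H))}{BH}.$$

Let $n=\omega(q_2)$, and let $X$ be a product of $n$ independent copies of $\xi$. Take copies $X_h$ of $X$, independent of one another and of $a$, and put
$$w_h=c_hk_{q_0q_1}(ah),\qquad W'=\sum_{0<|h|\le M}w_hX_h,$$
$$\rho_h=\frac{|\operatorname{Re}(\bar\lambda F(h/H))|^\alpha}H,\qquad Z_h=\frac{|k_{q_0q_1}(ah)|^\alpha}{\mu_\alpha(q_0q_1)}.$$
Then
$$|w_h|^\alpha\mu_\alpha^n=(1+o(1))A^{-1}\rho_hZ_h,\qquad\mathbb EZ_h\ll q_0,\qquad Z_h\le q_0C^{\omega(q_1)}.\tag{3.4}$$

Suppose that the following three assertions hold.

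**(I)** $\mathbb Ee^{iW}-\mathbb Ee^{iW'}\to0$.

**(II)** Let $\nu_h\ge0$ be non-random weights, and let $\delta$ satisfy $q_0C^{\omega(q_1)}\delta\to0$ for every fixed $C$. Suppose that every residue class to any modulus $d$ has weight $O(1/d+\delta)$, and that every class modulo $q_0$ has weight $(\nu+o(1))/q_0$, uniformly. Then $\sum\nu_hZ_h\to\nu$ in probability.

**(III)** Let $g$ be the standard normal density and $\sigma^2=\Lambda''(\alpha)$. As $n\to\infty$, uniformly for real $w\neq0$ and for $\alpha$ in a compact subset of $[1,2)$,
$$\mathbb E(1-\cos wX)=\frac{|w|^\alpha\mu_\alpha^n}{\sigma\sqrt n}\big(C_\alpha g(u)+o(e^{-|u|})\big),\qquad u=\frac{-\log|w|-n\Lambda'(\alpha)}{\sigma\sqrt n}.$$

Let us deduce Theorem 1. The variable $X$ is symmetric, so for fixed $a$ the mean of $e^{iW'}$ equals $\prod_h(1-x_h)$, where $x_h=\mathbb E_X(1-\cos w_hX)\ge0$. By (I) it suffices to show that
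$$\max_hx_h\to0,\qquad\sum_hx_h\to\Psi(\lambda)\quad\text{in probability.}\tag{3.5}$$

*Case (a).* Here $n\sim L$, $C_1=\pi/2$ and
$$\rho_h=\frac{|\theta(h/H)|}{|h|},\qquad\theta(v)=\frac{\operatorname{Im}(\bar\lambda(e(v)-1))}{2\pi}.$$
Put $u_h=(\log|h|-n\beta_1)/(\sigma\sqrt n)$. If $|h|\rho_hZ_h\ge1/L$, then the logarithm of this quantity is $O(L^{1/10})$. By (3.4), the value of $u$ corresponding to $w_h$ is then $u_h+O(L^{-2/5})$. Hence
$$x_h=\nu_hZ_h+o\Big(\frac{Z_he^{-|u_h|}}{|h|\sqrt n}\Big),\qquad\nu_h=\frac\pi2\,|\theta(h/H)|\,\frac{g(u_h)}{|h|\sigma\sqrt n}.$$
The sum of the error terms has expectation $o(1)$. For all other $h$, both $x_h$ and $\nu_hZ_h$ are $O(L^{-3/2}|h|^{-1})$, and their total is $O(L^{-1/2})$. Since $e^{-|u_h|}/|h|\le e^{-c\sqrt L}$, we also get $\max x_h\to0$.

The factor $g(u_h)/(|h|\sigma\sqrt n)$ is unimodal in $|h|$ and is $O((\log q)^{-c})$. Its total over each sign of $h$ tends to 1, and it is concentrated on $|h|=(\log q)^{\beta_1+o(1)}$. This exceeds $H$ by a power of $\log q$.

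Over such a range $h/H$ is equidistributed modulo 1 along every class modulo $q_0$. For fixed irrational $H$ this is Weyl's theorem. For $H\to\infty$ it follows by taking Riemann sums of step $q_0/H$ over each period. By partial summation, (II) applies with
$$\nu=\pi\int_0^1|\theta(v)|\,dv=\Psi(\lambda).$$
This proves (3.5).

*Case (b).* Now $\alpha\to\alpha_0$ and $\log H=nI(\alpha)+O(L^{1/10})$. By (III) and the choice of $A$,
$$x_h=\rho_hZ_h\big(e^{-u^2/2}+o(1)\big).$$
In particular $\max x_h\to0$. By (3.4),
$$-\log|w_h|=n\Lambda'(\alpha)+O\big(L^{1/10}+|\log(H\rho_hZ_h)|\big).$$
Thus $u=o(1)$ whenever $H\rho_hZ_h\ge1/L$.

Consider the contribution of the other $h$ to $\sum\rho_hZ_h$. Those with $|h|\le H\sqrt L$ give $O(L^{-1/2})$. Since $\rho_h\ll H^{-1}(1+|h|/H)^{-\alpha}$, the rest give a quantity with expectation $O(q_0L^{(1-\alpha)/2})$. So $\sum x_h-\sum\rho_hZ_h\to0$ in probability. Riemann sums show that (II) applies to $\nu_h=\rho_h$, with $\delta=1/H$ and $\nu=\Psi(\lambda)$.

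*Case (c).* Since $\mathbb EX^2=1$, weighting by $X^2$ defines a probability measure $\mathbb P^*$. The ratio $2x_h/w_h^2$ is the $\mathbb P^*$-mean of $2(1-\cos w_hX)/(w_hX)^2$.

Let $\beta<\infty$. The law of large numbers gives $\log|X|=(\frac14+o(1))L$ in $\mathbb P^*$-probability, because $\Lambda'(2)=\frac14$. On the other hand $|w_h|\le(\log q)^{-\beta/2+o(1)}$. If $\beta=\infty$, then $X$ is bounded and $\max|w_h|\to0$ by (3.4).

In both situations $w_hX\to0$ in $\mathbb P^*$-probability, uniformly in $h$ and $a$. Therefore $x_h=(\frac12+o(1))\rho_hZ_h$. As $\int|F|^2=1$ and $\int F^2=0$, assertion (II) applies to $\nu_h=\rho_h/2$ with $\nu=|\lambda|^2/4$.

Theorem 1 is thus reduced to (I)–(III).

**Notation.**

- $C$ and $c$ are positive constants, not necessarily the same at each occurrence. In §§ 3–5 they may depend on $\lambda$ and $\beta$.
- $\omega(q)$ and $\tau(q)$ count the prime divisors and the divisors of $q$.
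- $a$ and $b$ are uniformly random units. Their components modulo distinct prime powers are independent.
- $\|v\|$ is the Euclidean norm of a vector $v$.

## § 4. The main assertion

**Lemma 2.** *Let $p>2M$, let $J$ be even, and let $v_h$, $0<|h|\le M$, be real numbers with $\|v\|\le R$, where $R\ge1$. Put $V=\sum v_hk_p(ah)$ and $V'=\sum v_h\xi_h$. Then*
$$\mathbb Ee^{iV}-\mathbb Ee^{iV'}\ll\Big(\frac{2eR}{\sqrt J}\Big)^J+\frac{(4R\sqrt M)^J}{\sqrt p}.$$

**Proof.** The integers $h$ are non-zero and distinct modulo $p$, and $\sum|v_h|\le R\sqrt{2M}$. By Lemma 1,
$$\mathbb EV^j=\mathbb EV'^j+O\big(p^{-1/2}(4R\sqrt M)^j\big).$$
The Taylor polynomial of $e^{it}$ of degree $J-1$ has error at most $t^J/J!$. The $\xi_h$ are symmetric and bounded by 2, so $\mathbb EV'^J\le(2R\sqrt J)^J$. It remains to use $J!\ge(J/e)^J$. $\square$

**Theorem 4.** *Assertion (I) holds for typical $q$.*

**Proof.** Factor $k_q(ah)$ by (2.1). The twists are units independent of $h$, so they do not change the joint distribution of the factors. For the primes $p\mid q_2$ in turn, replace the vector $(k_p(ah))_h$ by a vector of new independent copies of $\xi$. After $n$ steps $W$ has become $W'$.

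At the step belonging to $p$, condition on all the other factors. The sum then has the form considered in Lemma 2. Since $\alpha\le2$, formula (3.3) gives
$$\mathbb E\|v\|^\alpha\le\sum_h\mathbb E|v_h|^\alpha\ll q_0A^{-1}\sum_h\rho_h.\tag{4.1}$$

If $\beta<\infty$, then $\sum\rho_h\ll\log M\ll L$, and (4.1) is $O(L^2)$. Take $R=L^4$ and $J=2\lceil L^9\rceil$. The event $\|v\|>R$ has probability $O(L^{-2})$. Outside it, the error in Lemma 2 is at most
$$2^{-J}+\exp\big(CL^{10}-L^{11}/2\big).$$
There are $O(L)$ steps, so the total error is $O(1/L)$.

If $\beta=\infty$, there is one step, and (4.1) is $O(q_0)$. Take $R=e^{z}$ and $J=2\lceil R^3\rceil$. Here $p>q^{1/z}$ and $M=q^{o(1)}$, so all the errors tend to zero if $z$ grows slowly enough. $\square$

## § 5. Estimation of the small primes and of the Sato–Tate product.

**Lemma 3.** *Assertion (II) holds.*

**Proof.** Fix $a$ modulo $q_0$ and write $Z_h=Y_hU_h$, where $Y_h$ and $U_h$ are the normalized factors belonging to $q_0$ and $q_1$. The sequence $Y_h$ is non-negative, has period $q_0$ and has mean 1. Hence the weights $\nu'_h=\nu_hY_h$ have total $\nu+o(1)$. They give weight $O(1/d+q_0\delta)$ to each class modulo any $d\mid q_1$.

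Put $d=(q_1,hh'(h-h'))$. By (2.2) and (3.1), the mean of $(U_h-1)(U_{h'}-1)$ is $o(1)$ if $d=1$, and is always $O(C^{\omega(d)})$.

Given $d$, assign each of its primes to one of $h$, $h'$, $h-h'$ and sum first over $h'$. This shows that the pairs belonging to $d$ have total weight $O(3^{\omega(d)}(1/d+q_0\delta))$. Consequently
$$\mathbb E\Big(\sum_h\nu_h'(U_h-1)\Big)^2\ll o(1)+\prod_{p\mid q_1}\Big(1+\frac Cp\Big)-1+q_0C^{\omega(q_1)}\delta=o(1).\qquad\square$$

**Lemma 4.** *Assertion (III) holds.*

**Proof.** Weight the law of each factor $\xi$ by $|\xi|^\alpha/\mu_\alpha$. Then $\log|\xi|$ has mean $\Lambda'(\alpha)$, variance $\sigma^2$ and bounded third absolute moment. Its density is proportional to $e^{(1+\alpha)t}\sqrt{4-e^{2t}}$, and so is log-concave.

Let $f_n$ be the density of $(\log|X|-n\Lambda'(\alpha))/(\sigma\sqrt n)$ under the weighted law. Convolution preserves log-concavity. By Lyapunov's theorem $f_n$ converges weakly to $g$, along any sequence of values of $\alpha$. For log-concave densities, weak convergence to $g$ implies
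$$\sup_ue^{|u|}|f_n(u)-g(u)|\to0$$
(see [5, Proposition 2]). Now
$$\mathbb E(1-\cos wX)=\frac{|w|^\alpha\mu_\alpha^n}{\sigma\sqrt n}\int_{\mathbb R}(1-\cos e^s)e^{-\alpha s}f_n\Big(u+\frac s{\sigma\sqrt n}\Big)\,ds.$$
The kernel $(1-\cos e^s)e^{-\alpha s}$ is $O(e^{-c|s|})$ and has integral $C_\alpha$. Also
$$f_n(u+t)=g(u)+O\big((o(1)+|t|)e^{|t|-|u|}\big).$$
Substitution gives the assertion. $\square$

This completes the proof of Theorem 1.

## § 6. Estimation of the discrepancy from above.

Call $r=q_0r_1$ *admissible* if $q_0$ is its $z$-smooth part, (3.1) holds with $r_1$ in place of $q_1q_2$, and $|\omega(r_1)-L|\le2L^{2/3}$. Every typical $q$ is admissible.

For admissible $r$, $\varepsilon\in\{1,-2\}$ and $hl\ne0$ we have
$$\mathbb E|S(h,lb^\varepsilon;r)|\le\sqrt r\,(h,l)^{2/3}e^{-(\kappa+o(1))L}.\tag{6.1}$$
Indeed, the normalized factor at $q_0$ is at most $\sqrt{q_0}$. At a prime $p\mid r_1$ we use (2.2) if $p\nmid hl$. If $p$ divides exactly one of $h,l$, the factor has modulus $p^{-1/2}\le\mu_1$. If $p$ divides both, it is at most $\sqrt p\le\mu_1p^{2/3}$.

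Since $\sum_{1\le h,l\le Q}(h,l)^{2/3}/(hl)\ll\log^2Q$, it follows for any fixed $E$ that
$$\mathbb E\sum_{0<|h|,|l|\le e^{EL}}\frac{|S(h,lb^\varepsilon;r)|}{|hl|}\le\sqrt r\,e^{-(\kappa+o(1))L}.\tag{6.2}$$

Now let $q$ be typical. Put $\psi(t)=\{t\}-\frac12$ and
$$G(s,t)=\sum_{xy\equiv a\ (q)}\psi(s-x/q)\,\psi(t-y/q).$$
Express the indicator of an interval through $\psi$. Sums containing only one factor $\psi$ are $O(\tau(q))$ by Möbius inversion. Thus
$$D_q(a)\ll\sup|G|+\tau(q).$$

Each row and each column contains at most one point. So $G$ is within $O(1)$ of a function with Lipschitz constant $O(q)$, and hence within $O(1)$ of a trigonometric polynomial of degree $q$ in each variable. Its square Fourier partial sum of any degree between $q$ and $2q$ therefore differs from $G$ by $O(\log^2q)$.

Put $s_{h,l}=S(h,al;q)/\sqrt q$. For a suitable degree this partial sum is a constant multiple of $\sqrt q$ times the sum of $O(\log^2q)$ dyadic blocks
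$$T_{U,V}(s,t)=\sum_{U\le|h|<2U,\ V\le|l|<2V}\frac{s_{h,l}}{hl}\,e(hs+lt).$$
We omit from the blocks all terms with $(h,l,q)>\log^4q$. By Weil's bound their total is
$$\ll\tau(q)\log^2q\sum_{d\mid q,\ d>\log^4q}d^{-3/2}\ll(\log q)^{-2}.$$

**Lemma 5.** *With an absolute constant $C$,*
$$\mathbb E\sup|T_{U,V}|^4\ll(\log q)^C\big(q^{-1/8}+\max(U,V)^{-1}\big).$$

**Proof.** By symmetry let $U\ge V$. The polynomial $T_{U,V}^2$ has $O(UV)$ frequencies, so $\sup|T_{U,V}|^4\ll UV\iint|T_{U,V}|^4$. Hence
$$\mathbb E\sup|T_{U,V}|^4\ll(UV)^{-3}\sum_{\substack{h_1+h_2=h_3+h_4\\ l_1+l_2=l_3+l_4}}\Big|\mathbb E\prod_{i\le4}s_{h_i,l_i}\Big|.$$
The sum has $O((UV)^3)$ terms.

Let $\Delta_j=h_1l_1-h_jl_j$ and $\Delta=\Delta_2\Delta_3\Delta_4$. At a prime $p\mid q/q_0$ the local mean is always $O(\prod_i(h_i,l_i,p))$. If $p\nmid\Delta$, we gain a further factor $p^{-1/2}$. When $p$ divides none of the $h_il_i$, this follows from Lemma 1, because the class $h_1l_1$ occurs only once. Otherwise it follows from the values of the degenerate factors given above. Thus
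$$\Big|\mathbb E\prod_is_{h_i,l_i}\Big|\ll(\log q)^C\Big(\frac{(\Delta,q)}q\Big)^{1/2}.$$

If all $(\Delta_j,q)\le q^{1/4}$, this is $O((\log q)^Cq^{-1/8})$. Otherwise some divisor $d>q^{1/4}$ of $q$ divides some $\Delta_j$. Fix the $l_i$, the variable $h_1$, and one more of the $h_i$ different from $h_j$. Then $h_j$ has $O(U(d,l_j)/d+1)$ possible values, and it determines the remaining variable.

The mean of $(d,l_j)$ over the range of $l_j$ is $O(\tau(q))$. So the number of these exceptional terms is
$$\ll(UV)^3\tau(q)^2\big(q^{-1/4}+U^{-1}\big).$$
Each of them is $O((\log q)^C)$, and the lemma follows. $\square$

Choose a large fixed $E$. By Lemma 5, the suprema of the blocks with $\max(U,V)>\frac12(\log q)^E$ have total expectation $O(1/\log q)$. The other blocks are covered by (6.2). Therefore
$$\mathbb ED_q(a)\le\sqrt q\,(\log q)^{-\kappa+o(1)}.$$
Markov's inequality gives the last inequality of Theorem 2. The middle one follows by partial summation in $y$.

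## § 7. An auxiliary statement for the lower bounds.

We now show that a single frequency is already as large as the upper bound permits.

**Lemma 6.** *Fix $0<\eta<\frac14$ and $\varepsilon\in\{1,-2\}$. Uniformly for admissible $r$, for all but $o(\varphi(r))$ units $b$ there is an integer $1\le h\le e^L$ such that*
$$|k_r(hb^\varepsilon)|/h\ge e^{-(\kappa+4\eta)L}.$$

**Proof.** Fix $b$ modulo $q_0$. Since $\mu_2(q_0)\ge1/q_0$, there is a class of $h$ modulo $q_0$ on which the factor of $k_r(hb^\varepsilon)$ belonging to $q_0$ has modulus at least $q_0^{-1/2}$.

Let $Q=e^{(\beta_1+2\eta)L}$, and let $\mathcal H$ be the set of $1\le h\le Q$ in this class with $(h,r_1)=1$. By (3.1), $|\mathcal H|\sim Q/q_0$. Let $U_h$ be the modulus of the factor belonging to $r_1$, divided by $\mu_1^{\omega(r_1)}$. Put
$$V_h=U_h\,\mathbf 1\{|\log U_h-\beta_1L|\le\eta L\}.$$

By (2.2), $\mathbb EU_h=1+o(1)$. For fixed small $s$ of either sign, the equidistribution given by Lemma 1 yields
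$$\mathbb EU_h^{1+s}=\exp\big(L(\Lambda(1+s)-(1+s)\Lambda(1)+o(1))\big)=\exp\big(L(s\beta_1+O(s^2)+o(1))\big).$$
Each of the two tails removed from $U_h$ therefore has expectation at most $\exp(L(-|s|\eta+O(s^2)+o(1)))$. Hence $\mathbb EV_h=1+o(1)$.

For $h\ne h'$ we have
$$\mathbb EV_hV_{h'}\le\mathbb EU_hU_{h'}\le(1+o(1))\,C^{\omega((h-h',r_1))}.$$
For given $h$ and $d\mid r_1$, at most $2Q/(q_0d)$ elements $h'\ne h$ of $\mathcal H$ satisfy $d\mid h-h'$. Since $\sum_{p\mid r_1}1/p=o(1)$, the terms with $h\neq h'$ total at most $(1+o(1))|\mathcal H|^2$. The diagonal terms total $O(|\mathcal H|e^{(\beta_1+\eta)L})=o(|\mathcal H|^2)$.

By Chebyshev's inequality, some $V_h$ is non-zero with probability $1-o(1)$. For this $h$,
$$|k_r(hb^\varepsilon)|/h\ge q_0^{-1/2}\mu_1^{\omega(r_1)}e^{(\beta_1-\eta)L}/Q=e^{-(\kappa+3\eta+o(1))L}.\qquad\square$$

Partial summation gives
$$|S(h,a;q)|\le(1+2\pi h)\max_N|K_q(a,N)|.$$
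So Lemma 6, with $r=q$, $\varepsilon=1$ and a smaller value of $\eta$, completes the proof of Theorem 2.

## § 8. Estimation of the diaphony of modular inverses.

Let $x<q\le2x$. We now take $L=\log\log x$, let $z$ depend only on $x$, and put $Y=x^{1/L^2}$. Write $q=rm$, where $r$ is the $Y$-smooth part of $q$.

The means of $\log r$ and $\omega(m)$ are $O(\log Y)$ and $O(\log L)$. After discarding $o(x)$ integers we may therefore assume that $r$ is admissible, $m$ is squarefree, and
$$r\le x^{1/L},\qquad\omega(m)\le L^{1/10},\qquad\tau(q)\le\log x.$$

We use the upper bound sieve [10] in the following form. Suppose that a non-negative sequence has sum $\mathcal X/d+O(\mathcal E)$ over the multiples of each $d\le Y$ coprime to $r$. Then its sum over the integers free of primes $p\le Y$ is
$$\ll\frac r{\varphi(r)}\frac{\mathcal X}{\log Y}+Y^2\mathcal E.\tag{8.1}$$

In particular, the number of $q$ with given $r$ and given class of $m$ modulo $r$ is $O(x/(r\varphi(r)\log Y))$. The sum of $1/r$ over $Y$-smooth $r$ is $O(\log Y)$. This gives the following principle:

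$(*)$ *If for each $r$ we exclude $o(\varphi(r))$ classes of $m$ modulo $r$, uniformly in $r$, then we exclude only $o(x)$ integers $q$.*

*The upper bound.* Consider the series for $\varphi(q)^2\mathfrak F(q)^2$. The terms with $hl=0$ involve Ramanujan sums and contribute $O(\tau(q))$. By Weil's bound and the inequality $(h,l)\le|hl|^{1/2}$, the remaining terms with $\max(|h|,|l|)>e^{8L}$ contribute $O(q/\log^2x)$.

In all other terms $h$ and $l$ are coprime to $m$, and
$$|S(h,l;q)|\le2^{\omega(m)}\sqrt m\,|S(h,l\bar m^2;r)|.$$
The square root of their contribution is at most $\sum|S(h,l;q)|/|hl|$. By (6.2) with $\varepsilon=-2$, Markov's inequality and $(*)$, this is at most $\sqrt q\,e^{-(\kappa+o(1))L}$ for almost all $q$. Since $q/\varphi(q)\ll L$, the upper bound follows.

*The lower bound.* Fix a small $\eta>0$ and suppose that no prime factor of $q$ exceeds $x^{2/3-\eta}$. By Lemma 6 and $(*)$, apart from $o(x)$ integers $q$ there is an $h\le e^L$ with
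$$|k_r(h\bar m^2)|/h\ge e^{-(\kappa+4\eta)L}.$$
Take the least such $h$. It depends only on $r$ and on $m$ modulo $r$. We claim that, with $o(x)$ further exceptions,
$$\big|k_p\big(h\,\overline{(q/p)}^{\,2}\big)\big|\ge1/L\quad\text{for every }p\mid m.\tag{8.2}$$

Put $j=\lceil L^2\rceil$ and $P(t)=2(1-t^2/4)^j$. This polynomial is non-negative on $[-2,2]$, is at least 1 for $|t|\le1/L$, and satisfies $\mathbb EP(\xi)\ll1/L$.

Write $m=pm'$, and fix $r$, $p$ and the class of $m'$ modulo $r$. This fixes $h$. Consider the function of $m'$ modulo $p$ equal to $P(k_p(h\,\overline{rm'}^{\,2}))$ for $p\nmid m'$, and to zero otherwise. By Lemma 1 its mean is $O(1/L)$, and its other normalized Fourier coefficients are $O(2^jp^{-1/2})$.

Completing the sums over arithmetic progressions, we may apply (8.1) with
$$\mathcal X\ll\frac x{Lr^2p},\qquad\mathcal E=2^j\sqrt p\log p.$$
The quantities $r$, $Y$ and $2^j$ are $x^{o(1)}$, while $p^{3/2}\le x^{1-3\eta/2}$. Hence the number of $m'$ for which the inequality in (8.2) fails is
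$$\ll\frac x{L\,r\varphi(r)\,p\log Y}.$$
Summing over the classes of $m'$, over $r$ and over $Y<p\le x$ gives $O(x(\log L)/L)$. This proves the claim.

By (2.1), (8.2) and the bound for $\omega(m)$, we obtain
$$\mathfrak F(q)\ge\frac{\sqrt q\,|k_q(h)|}{h\,\varphi(q)}\ge q^{-1/2}e^{-(\kappa+4\eta+o(1))L}.$$
The integers with a prime factor between $x^{2/3-\eta}$ and $q^{2/3}$ form a proportion $O(\eta)$. By Mertens' theorem, those with a prime factor above $q^{2/3}$ have density $\log\frac32$. Letting $\eta\to0$ proves Theorem 3.
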